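\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{thmF}{Theorem F}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\euV}{\mathscr{V}}
\newcommand{\euE}{\mathscr{E}}
\newcommand{\dH}{\mathrm{dH}}
\newcommand{\ccd}{\mathrm{cd}}
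\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[The Stallings--Swan--Dunwoody theorem for t.d.l.c.~groups]{The Stallings--Swan--Dunwoody theorem for totally disconnected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a totally disconnected locally compact (= t.d.l.c.) group has rational discrete cohomological dimension at most $1$ if, and only if, it is the fundamental group of a graph of profinite groups (cf.~Thm.~C). No compact generation, unimodularity or countability is assumed, and the ``only if'' part holds over every non-zero ring of coefficients. In particular, these groups are coherent. We also prove that a compactly generated t.d.l.c.~group is accessible whenever its compact open subgroups have bounded Haar measure (cf.~Thm.~F). This answers two questions of Castellano, Marchionna and Weigel.
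\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Groups of integral cohomological dimension one are free, by the work of J.~R.~Stallings~\cite{stall} and R.~G.~Swan~\cite{swan}. Over other rings torsion may occur, and the complete picture is due to M.~J.~Dunwoody~\cite{dun}.

\begin{thmA}[M.~J.~Dunwoody, 1979]
Let $R$ be a non-zero commutative ring. A discrete group $G$ satisfies $\ccd_R(G)\leq 1$ if, and only if, it is the fundamental group of a graph of finite groups whose orders are units in $R$.
\end{thmA}

I.~Castellano and Th.~Weigel~\cite{cw} introduced the rational discrete cohomological dimension $\ccd_\Q(G)$ of a t.d.l.c.~group $G$, and showed that $\ccd_\Q(G)\leq 1$ if $G$ is the fundamental group of a graph of profinite groups. The converse has been proved for two classes of compactly generated groups. The first was treated by Castellano~\cite[Theorem~B]{cast}, building on an accessibility theorem of Y.~Cornulier~\cite{cor}. The second was treated by Castellano, B.~Marchionna and Weigel~\cite[Theorem~B]{cmw}, who call $G$ \emph{$\CO$-bounded} if the Haar measures of its compact open subgroups have a finite upper bound. This condition forces $G$ to be unimodular.

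\begin{thmB}[\cite{cast,cmw}]
Let $G$ be a compactly generated t.d.l.c.~group with $\ccd_\Q(G)\leq 1$. If $G$ is compactly presented or $\CO$-bounded, then $G$ is the fundamental group of a finite graph of profinite groups.
\end{thmB}

The purpose of this paper is to remove all the additional hypotheses, compact generation included.

\begin{thmC}[cf.~Corollary~\ref{cor:rat}]
For an arbitrary t.d.l.c.~group $G$ the following are equivalent:
\begin{itemize}
\item[(i)] $\ccd_\Q(G)\leq 1$;
\item[(ii)] $G$ acts on a tree with compact open vertex stabilisers;
\item[(iii)] $G$ is isomorphic to the fundamental group of a graph of profinite groups.
\end{itemize}
If $G$ is compactly generated, the graph in \textup{(iii)} can be chosen finite.
\end{thmC}

Part (a) of the next corollary answers \cite[Question~D]{cmw}. Part (c) concerns the Mackey and Bredon cohomological dimensions with respect to the family of compact open subgroups. Castellano, N.~Mazza and B.~Nucinkis~\cite{cmn} ask when the Bredon dimension equals $\ccd_\Q(G)$.

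\begin{corD}
Let $G$ be a t.d.l.c.~group with $\ccd_\Q(G)\leq 1$.
\begin{itemize}
\item[(a)] Every compactly generated closed subgroup of $G$ is compactly presented, i.e., $G$ is coherent.
\item[(b)] If $G$ is compactly generated and unimodular, then it is $\CO$-bounded.
\item[(c)] The Mackey and Bredon dimensions of $G$ are both equal to $\ccd_\Q(G)$.
\end{itemize}
\end{corD}

\begin{proof}
(a) Such a subgroup has $\ccd_\Q\leq 1$ by \cite[Proposition~3.7]{cw}. By Theorem~C it is the fundamental group of a finite graph of profinite groups, so it is compactly presented (cf.~\cite[Theorem~B]{cast}).

(b) Every compact open subgroup is conjugate into one of finitely many profinite vertex groups, and conjugation preserves the Haar measure.

(c) By the main theorem of \cite{cmn}, the Mackey dimension lies between $\ccd_\Q(G)$ and the Bredon dimension. If $G$ is compact, all three vanish. Otherwise $\ccd_\Q(G)=1$. The fixed points of a compact open subgroup in the Bass--Serre tree form a non-empty subtree, so the Bredon chain complex of this tree is a free resolution of length $1$ of the constant module.
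\end{proof}

Our argument does not depend on the coefficients. We say that a profinite group has \emph{invertible order} in a ring $R$ if the index of each of its open subgroups is a unit in $R$. For discrete groups, part (b) below is Theorem~A.

\begin{thmE}[cf.~Theorems~\ref{thm:ring} and~\ref{thm:iff}]
Let $G$ be a t.d.l.c.~group and $R$ a ring with $1\neq 0$.
\begin{itemize}
\item[(a)] If $\ccd_R(G)\leq 1$, then $G$ is the fundamental group of a graph of profinite groups.
\item[(b)] Suppose that some compact open subgroup of $G$ has invertible order in $R$. Then $\ccd_R(G)\leq 1$ if, and only if, $G$ is the fundamental group of a graph of profinite groups of invertible order in $R$.
\end{itemize}
\end{thmE}

The hypothesis in (b) cannot be dropped (cf.~Remark~\ref{rem:modp}). There is also a version of Theorem~C relative to an open subgroup (cf.~Theorem~\ref{thm:rel}).

In \cite{cmw}, the $\CO$-bounded case of Theorem~B is obtained by proving that the group is accessible. For discrete groups, P.~A.~Linnell~\cite{lin} showed that finite generation and a bound on the orders of the finite subgroups imply accessibility, whatever the dimension. Our last result extends his theorem to t.d.l.c.~groups and answers \cite[Question~F]{cmw}.

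\begin{thmF}[cf.~Theorem~\ref{thm:acc}]
Every compactly generated $\CO$-bounded t.d.l.c.~group is accessible.
\end{thmF}

The proof of Theorem~C makes no use of accessibility or of Haar measure. If $\ccd_R(G)\leq 1$ and $H$ is a compact open subgroup, the derivation $g\mapsto gH-H$ lifts to a derivation $d$ with values in a permutation module $R[E]$ with compact open stabilisers. For a $G$-invariant set $D\subseteq E$, the elements $g$ with $d(g)\in R[D]$ form an open subgroup $G_D$. Since $d$ is a lift, adding finitely many orbits to a suitable $D$ enlarges $G_D$ only within a group that is finitely generated over $G_D$. In such a group $G_D$ is a vertex group of a splitting over compact open subgroups. These splittings are then assembled by transfinite induction.

Several ingredients come from the discrete theory. We rely on the nested generating sets of cuts of W.~Dicks and Dunwoody~\cite{dd}, and Proposition~\ref{prop:fg} is modelled on the finitely generated case of their Almost Stability Theorem (see also \cite{dicks}). We neither use nor prove a t.d.l.c.~version of the general case of that theorem. Exhausting a module by countably generated pieces is a device of I.~Kaplansky~\cite{kap}, and reductions of this kind underlie the passage to infinitely generated groups in \cite{swan,cohen,dun,dd}. The idea of bounding splittings by a von Neumann trace is Linnell's, and it was brought to t.d.l.c.~groups in \cite{cmw}. We implement it with the mass-transport principle of \cite{blps}.

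\subsection*{Organisation}
Section~\ref{s:prel} collects what we need on discrete modules, derivations and trees. Section~\ref{s:fg} attaches a tree to a derivation on a group that is finitely generated over the kernel of that derivation. Section~\ref{s:cd} contains the transfinite construction and the proofs of Theorems~C and~E. Theorem~F is proved in Section~\ref{s:acc}, which is independent of Sections~\ref{s:fg} and~\ref{s:cd}.

\subsection*{Conventions}
Throughout, $G$ is a t.d.l.c.~group and $R$ is a ring with $1\neq 0$. Isomorphisms of groups are topological. In a graph of profinite groups the edge groups embed as open subgroups, and the fundamental group carries the group topology in which the vertex groups are open. The sets of vertices and of geometric edges of a tree $T$ are denoted by $\euV(T)$ and $\euE(T)$.

\section{Discrete cohomology and trees: a summary}\label{s:prel}

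\subsection{Permutation modules}
A $G$-set is \emph{discrete} if its point stabilisers are open, \emph{proper} if they are compact and open, and \emph{$G$-finite} if it has finitely many orbits. For an element $m$ of the permutation module $R[E]$, we write $m(e)$ for the coefficient of $e\in E$ and $\supp(m)$ for the finite set where $m(e)\neq 0$.

\begin{fact}\label{fact:proper}
Let $E$ be a proper $G$-set.
\begin{itemize}
\item[(a)] For finite $F,F'\subseteq E$, the set $\{g\in G\mid gF\cap F'\neq\emptyset\}$ is compact. In particular, finite non-empty subsets of $E$ and non-zero elements of $R[E]$ have compact open stabilisers.
\item[(b)] Let $\Omega$ be a $G$-finite discrete $G$-set, and let $\omega\mapsto F_\omega$ be a $G$-map from $\Omega$ to the set of finite subsets of $E$. Then each $e\in E$ lies in $F_\omega$ for only finitely many $\omega$.
\end{itemize}
\end{fact}

\begin{proof}
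The set in (a) is a finite union of cosets of point stabilisers. The stabilisers mentioned in (a) are open subgroups contained in such a set. For (b), fix $\omega$. By (a), the set $\{g\mid e\in gF_\omega\}$ is compact, so it meets only finitely many cosets of the open subgroup $G_\omega$.
\end{proof}

\subsection{Discrete cohomology}\label{ss:coh}
A left $R[G]$-module is \emph{discrete} if it is discrete as a $G$-set. These modules form an abelian category with enough injectives, and $\dH^n(G,-)=\Ext^n(R,-)$ denotes the $n$-th right derived functor of $M\mapsto M^G$ on this category. The dimension $\ccd_R(G)$ is the supremum of the $n$ for which this functor is non-zero. For $R=\Q$ these are the definitions of \cite{cw}. For an open subgroup $H\leq G$ we put
\[
N_H^G:=\ker\big(R[G/H]\to R\big),
\]
the kernel of the augmentation map.

If $U\leq G$ is compact, open and of invertible order in $R$, then $M\mapsto M^U$ is exact by averaging, so $R[G/U]$ is projective. Open subgroups of $U$ again have invertible order. Hence, if such a $U$ exists, every discrete module is a quotient of a projective module $R[E]$, where $E$ is proper with stabilisers of invertible order. For $R=\Q$ this applies to every $G$.

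\subsection{Derivations}
A \emph{derivation} $d\colon G\to M$ is a map satisfying $d(gh)=d(g)+g\,d(h)$. Its kernel $\ker d:=\{g\mid d(g)=0\}$ is a subgroup. The \emph{affine action} associated with $d$ is
\[
g\ast m:=gm+d(g),\qquad g\in G,\ m\in M.
\]
The orbit of $0$ is $d(G)\simeq G/\ker d$, and $g\ast m-g\ast m'=g(m-m')$.

\begin{fact}\label{fact:affine}
Let $E$ be a proper $G$-set and $d\colon G\to R[E]$ a derivation. If a closed subgroup $K\leq G$ has a finite affine orbit with more than one point, then $K$ is compact.
\end{fact}

\begin{proof}
The union of the sets $\supp(m-m')$, for $m,m'$ in that orbit, is finite, non-empty and $K$-invariant. Now apply Fact~\ref{fact:proper}(a).
\end{proof}

\subsection{Actions on trees}\label{ss:trees}
A \emph{$\CO$-tree for $G$} is a tree on which $G$ acts without inversions and with compact open edge stabilisers. Its vertex stabilisers are open, and a single vertex is allowed. It is \emph{proper} if the vertex stabilisers are compact, and \emph{cocompact} if $\euV(T)$ and $\euE(T)$ are $G$-finite. By Bass--Serre theory~\cite[\S I.5]{serre}, $G$ has a proper (and cocompact) $\CO$-tree if, and only if, it is the fundamental group of a (finite) graph of profinite groups.

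A compact subgroup of $G$ has finite orbits on a $\CO$-tree and therefore fixes a vertex. This permits the following standard construction.

\begin{lem}\label{lem:blow}
Let $T$ be a $\CO$-tree for $G$. For each $v$ in a set of representatives of $G\backslash\euV(T)$, let $T_v$ be a $\CO$-tree for $G_v$. Then there is a $\CO$-tree $T'$ for $G$ which contains each $T_v$ as a $G_v$-subtree and satisfies, as $G$-sets,
\[
\euV(T')=\bigsqcup_v G\times_{G_v}\euV(T_v),\qquad
\euE(T')=\euE(T)\sqcup\bigsqcup_v G\times_{G_v}\euE(T_v).
\]
In particular, a vertex of $T_v$ has the same stabiliser in $G$ as in $G_v$.
\end{lem}

\begin{proof}
The forest $\bigsqcup_v G\times_{G_v}T_v$ has one component $Y_w$ for each $w\in\euV(T)$. Let $e$ represent an orbit of edges of $T$, with endpoints $w$ and $w'$. The compact group $G_e$ fixes vertices $y\in Y_w$ and $y'\in Y_{w'}$. For $g\in G$, attach the edge $ge$ to $gy$ and $gy'$. The resulting graph is a tree, because collapsing the subtrees $Y_w$ gives back $T$.
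\end{proof}

We say that $T'$ is obtained from $T$ by \emph{blowing up}.

\section{The tree of a derivation}\label{s:fg}

\subsection{Nested sets of cuts}\label{ss:cuts}
Let a group $L$ act on a connected graph $X$ with vertex set $V$. The graph need not be locally finite. For $A\subseteq V$, let $\delta A$ be the set of edges with exactly one endpoint in $A$. The set $A$ \emph{separates} two vertices if it contains exactly one of them, and it is \emph{tight} if both $A$ and $A^c=V\setminus A$ span connected subgraphs. A family of subsets of $V$ is \emph{nested} if, for any two members $A$ and $B$, one of $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is empty. We quote two results.

\begin{thm}[{\cite[II.2.20 and II.2.21]{dd}, see also \cite[Theorem~2.1]{ham}}]\label{thm:DD}
For every $n\geq 1$ there is an $L$-invariant nested family $\caC$ of tight sets $A\subseteq V$ with $|\delta A|\leq n$, such that every $B\subseteq V$ with $|\delta B|\leq n$ lies in the Boolean algebra generated by $\caC$.
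\end{thm}

We may assume that $\caC$ is closed under complements and does not contain $\emptyset$. By \cite[Proposition~4.1]{tw}, a given edge lies in $\delta A$ for only finitely many tight sets $A$ with $|\delta A|\leq n$. Hence any two vertices are separated by only finitely many members of $\caC$.

\begin{thm}[{\cite[2.1]{dun}, \cite[II.1.5]{dd}, in the form given in \cite[\S4]{dicks}}]\label{thm:tree}
Let $\caC$ be an $L$-invariant nested family of non-empty subsets of $V$, closed under complements, such that any two points are separated by only finitely many members. Then $L$ acts without inversions on a tree $T$ with $\euE(T)=\caC$, and there is an $L$-map $\nu\colon V\to\euV(T)$ such that the edges of the geodesic $[\nu(x),\nu(y)]$ are exactly the members of $\caC$ separating $x$ and $y$.
\end{thm}

Here $A$ and $A^c$ are distinct edges, so $T$ is the barycentric subdivision of the usual structure tree.

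\subsection{Groups finitely generated over the kernel}
We say that a group $L$ is \emph{finitely generated over} a subgroup $Z$ if $L=\langle Z,S\rangle$ for some finite set $S$. In the next proposition the kernel need not be compactly generated.

\begin{prop}\label{prop:fg}
Let $L$ be a t.d.l.c.~group, $E$ a proper $L$-set and $d\colon L\to R[E]$ a derivation. Suppose that $\ker d$ is open and that $L$ is finitely generated over $\ker d$. Then there is a $\CO$-tree $T$ for $L$ such that
\begin{itemize}
\item[(a)] $\ker d$ is the stabiliser of a vertex of $T$;
\item[(b)] every non-compact vertex stabiliser fixes a point of $R[E]$ under the affine action.
\end{itemize}
\end{prop}

\begin{proof}
If $L=\ker d$, take a single vertex. Otherwise write $L=\langle\ker d,S\rangle$ with $S\subseteq L\setminus\ker d$ finite. The support of every $d(g)$ lies in the $L$-invariant set generated by the supports of the $d(s)$, $s\in S$. So we may assume that $E$ is $L$-finite.

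\smallskip
\emph{Step 1: the tree.} Let $X$ be the graph with vertex set $V=d(L)$ and edges $\{g\ast 0,\,gs\ast 0\}$ for $g\in L$ and $s\in S$. The group $L$ acts on $X$ affinely. The component of $0$ is preserved by $\ker d$ and by $S$, so $X$ is connected. Let $P$ be the $L$-finite set of ordered pairs of adjacent vertices. The stabiliser of $(x,y)\in P$ is open and fixes $x-y\neq 0$ under the linear action. Hence $P$ is a proper $L$-set.

Apply Fact~\ref{fact:proper}(b) to the map $(x,y)\mapsto\supp(x-y)$ on $P$. For each $e\in E$, it shows that only finitely many $(x,y)\in P$ satisfy $x(e)\neq y(e)$. Their number depends only on the orbit of $e$, so it is bounded by some $n$ independent of $e$. Consequently each level set $B$ of the function $V\to R$, $x\mapsto x(e)$, satisfies $|\delta B|\leq n$. As $X$ is connected, this function has only finitely many level sets.

Let $\caC$, $T$ and $\nu$ be given by \S\ref{ss:cuts} for this $n$. Since $X$ is connected, a member $A\in\caC$ is determined by the finite non-empty set $P\cap(A\times A^c)$. By Fact~\ref{fact:proper}(a), $\caC$ is a proper $L$-set. Thus $T$ is a $\CO$-tree for $L$.

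\smallskip
\emph{Step 2: proof of \textup{(a)}.} By Theorem~\ref{thm:DD}, for every $e\in E$ there is a finite set $\caC_e\subseteq\caC$ such that, for all $x,y\in V$,
\begin{equation}\label{eq:Ce}
x(e)\neq y(e)\ \Longrightarrow\ \text{some member of $\caC_e$ separates $x$ and $y$}.
\end{equation}
If $\caC_e$ has this property for $e$, then $g\caC_e$ has it for $ge$. The compact group $L_e$ has finite orbits on $\caC$, so $\caC_e$ can be enlarged to a finite $L_e$-invariant set. Doing this for one $e$ in each orbit, we may assume that $\caC_{ge}=g\caC_e$ for all $g$ and $e$. By \eqref{eq:Ce} the map $\nu$ is injective, so the stabiliser of $\nu(0)$ is $\ker d$.

\smallskip
\emph{Step 3: proof of \textup{(b)}.} Let $t$ be a vertex whose stabiliser $K$ is non-compact, and put
\[
F:=\{e\in E\mid \caC_e\text{ contains an edge of }[t,\nu(0)]\}.
\]
Fact~\ref{fact:proper}(b), applied to $e\mapsto\caC_e$, shows that $F$ is finite. For $g,h\in K$ the geodesic $[\nu(d(g)),\nu(d(h))]$ is contained in $g[t,\nu(0)]\cup h[t,\nu(0)]$. If $e\notin gF\cup hF$, this geodesic contains no member of $\caC_e$. Hence \eqref{eq:Ce} gives
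\begin{equation}\label{eq:agree}
d(g)(e)=d(h)(e)\qquad\text{for all }g,h\in K\text{ and }e\notin gF\cup hF.
\end{equation}
Given $e\in E$, the set $\{g\in L\mid e\in gF\}$ is compact, whereas $K$ is closed and non-compact. So there is $g\in K$ with $e\notin gF$, and we define $a(e):=d(g)(e)$. By \eqref{eq:agree} this is independent of $g$. Taking $g=1$ shows that $a$ vanishes outside $F$, so $a\in R[E]$. Finally, let $h\in K$ and $e\in E$, and choose $g\in K$ with $e\notin gF$. Then $he\notin hgF$, and
\[
(h\ast a)(he)=d(g)(e)+d(h)(he)=d(hg)(he)=a(he).
\]
Thus $K$ fixes $a$.
\end{proof}

\section{T.d.l.c.~groups with $\ccd_R(G)\leq 1$}\label{s:cd}

All the results of this section are derived from the following statement.

\begin{thm}\label{thm:main}
Let $H\leq G$ be an open subgroup, $E$ a proper $G$-set, and $\partial\colon R[E]\to N_H^G$ a homomorphism of $R[G]$-modules. Let $d\colon G\to R[E]$ be a derivation with
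\begin{equation}\label{eq:lift}
\partial d(g)=gH-H\qquad\text{for all }g\in G.
\end{equation}
Suppose that the subgroup $\ker d\leq H$ is open and of finite index in $H$. Then $G$ has a $\CO$-tree in which $\ker d$ is a vertex stabiliser and every vertex stabiliser has a finite orbit on $G/H$.
\end{thm}

We keep these hypotheses throughout \S\ref{ss:filt} and \S\ref{ss:ind}.

\subsection{A filtration by open subgroups}\label{ss:filt}
For every orbit $O\subseteq E$, choose $e_O\in O$ and a finite set $S_O\subseteq G$ with $\supp(\partial e_O)\subseteq\{sH\mid s\in S_O\}$. For a $G$-invariant set $D\subseteq E$, let $d_D\colon G\to R[E\setminus D]$ be the composite of $d$ with the coordinate projection. This is a derivation. We associate two open subgroups with $D$:
\[
G_D:=\ker d_D=\{g\in G\mid \supp d(g)\subseteq D\},\qquad
L_D:=\Big\langle H\cup\bigcup_{O\subseteq D}S_O\Big\rangle.
\]
Both increase with $D$. Moreover $G_\emptyset=\ker d$, $G_E=G$ and $L_\emptyset=H$.

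\begin{lem}\label{lem:GD}
Let $D\subseteq E$ be $G$-invariant.
\begin{itemize}
\item[(a)] One has $G_D\leq L_D$.
\item[(b)] If a subgroup $K\leq G$ fixes a point of $R[E\setminus D]$ under the affine action associated with $d_D$, then $K$ has a finite orbit on $G/L_D$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\pi\colon R[G/H]\to R[G/L_D]$ be the natural map. For an orbit $O\subseteq D$, the element $\partial e_O$ has augmentation $0$ and is supported on $L_D/H$. Hence $\pi\partial e_O=0$, and by equivariance $\pi\partial$ vanishes on $R[D]$. So \eqref{eq:lift} yields
\[
gL_D-L_D=\pi\partial d_D(g)\qquad\text{for all }g\in G.
\]
This proves (a). Suppose now that $ga+d_D(g)=a$ for all $g\in K$. Applying $\pi\partial$ shows that $L_D+\pi\partial a\in R[G/L_D]$ is fixed by $K$. This element has augmentation $1\neq0$, so its support is a finite non-empty $K$-invariant set.
\end{proof}

\begin{lem}\label{lem:chain}
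There are an ordinal $\lambda$ and an increasing family $(D_\alpha)_{\alpha\leq\lambda}$ of $G$-invariant subsets of $E$ such that:
\begin{itemize}
\item[(a)] $D_0=\emptyset$ and $D_\lambda=E$;
\item[(b)] $D_{\alpha+1}\setminus D_\alpha$ is $G$-finite for every $\alpha<\lambda$;
\item[(c)] if $\beta\leq\lambda$ is a non-zero limit ordinal, then $D_\beta=\bigcup_{\alpha<\beta}D_\alpha$ and $L_{D_\beta}=G_{D_\beta}$.
\end{itemize}
\end{lem}

\begin{proof}
The set $d(H)$ is finite, because $\ker d$ has finite index in $H$. For an orbit $O\subseteq E$ define $G$-finite sets $C_n(O)$ recursively. Put $C_0(O):=\emptyset$, and let $C_{n+1}(O)$ be the smallest $G$-invariant set which contains $O$, $C_n(O)$, and $\supp d(g)$ for all $g\in H\cup\bigcup_{O'\subseteq C_n(O)}S_{O'}$. By construction,
\begin{equation}\label{eq:closure}
L_{C_n(O)}\leq G_{C_{n+1}(O)}\qquad\text{for all }n\geq 0.
\end{equation}
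Enumerate the orbits as $(O_\gamma)_{\gamma<\kappa}$. Put $\lambda:=\omega\kappa$, $D_\lambda:=E$, and
\[
D_{\omega\gamma+n}:=C_n(O_\gamma)\cup\bigcup_{\gamma'<\gamma}\ \bigcup_{m\geq 0}C_m(O_{\gamma'})\qquad(\gamma<\kappa,\ n\geq 0).
\]
Then (a), (b) and the first part of (c) hold. Let $\beta=\omega\gamma$ with $0<\gamma\leq\kappa$. The group $L_{D_\beta}$ is generated by the groups $L_{C_m(O_{\gamma'})}$ with $\gamma'<\gamma$ and $m\geq0$. By \eqref{eq:closure} these lie in $G_{D_\beta}$. The opposite inclusion is Lemma~\ref{lem:GD}(a).
\end{proof}

Write $G_\alpha:=G_{D_\alpha}$. Then $G_0=\ker d$ and $G_\lambda=G$. Since each $d(g)$ has finite support, $G_\beta=\bigcup_{\alpha<\beta}G_\alpha$ for every non-zero limit ordinal $\beta\leq\lambda$.

\subsection{Construction of the tree}\label{ss:ind}

\begin{defn}
An open subgroup of $G$ is \emph{small} if it has a finite orbit on $G/H$. It is \emph{tame} if it has a $\CO$-tree whose vertex stabilisers are small.
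\end{defn}

Compact open subgroups are small, and small subgroups are tame. Both properties pass to conjugates and to open subgroups. By Lemma~\ref{lem:blow}, an open subgroup is tame as soon as it has a $\CO$-tree with tame vertex stabilisers.

\begin{prop}\label{prop:step}
Let $\alpha<\lambda$, and write $\alpha=\beta+n$ with $n$ finite and $\beta$ zero or a limit ordinal. Suppose that $G_\beta$ is tame. Then $G_{\alpha+1}$ has a $\CO$-tree whose vertex stabilisers are tame and include $G_\alpha$.
\end{prop}

\begin{proof}
Put $L:=L_{D_{\alpha+1}}$. By Lemma~\ref{lem:GD}(a), $G_\beta\leq G_\alpha\leq G_{\alpha+1}\leq L$. Since $D_{\alpha+1}\setminus D_\beta$ is $G$-finite, $L$ is finitely generated over $L_{D_\beta}$. Now $L_{D_\beta}=G_\beta$ if $\beta>0$, while $L_{D_0}=H$ contains $G_0$ with finite index. In both cases $L$ is finitely generated over $G_\beta$, and hence also over $G_\alpha$.

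We first show that $L$ is tame. Apply Proposition~\ref{prop:fg} to the restriction of $d_{D_\beta}$ to $L$, whose kernel is $G_\beta$. It suffices to show that each non-compact vertex stabiliser $K$ of the resulting $\CO$-tree is tame. By Proposition~\ref{prop:fg}(b) and Lemma~\ref{lem:GD}(b), $K$ has a finite orbit on $G/L_{D_\beta}$. If $\beta=0$, this says that $K$ is small. If $\beta>0$, then $G/L_{D_\beta}=G/G_\beta$ is isomorphic to the orbit of $0$ under the affine action of $G$ on $R[E\setminus D_\beta]$. As $K$ is non-compact, Fact~\ref{fact:affine} shows that the finite orbit is a single point. So $K$ lies in a conjugate of $G_\beta$, and is tame.

Now apply Proposition~\ref{prop:fg} to the restriction of $d_{D_\alpha}$ to $L$. This gives a $\CO$-tree for $L$ in which $G_\alpha$ is a vertex stabiliser. Restrict the action to $G_{\alpha+1}$. Then $G_\alpha$ is still a vertex stabiliser. All vertex stabilisers are open subgroups of $L$, so they are tame.
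\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct, for every $\alpha\leq\lambda$, a $\CO$-tree $T_\alpha$ for $G_\alpha$ with small vertex stabilisers, such that:
\begin{itemize}
\item[($\dagger$)] for all $\alpha'<\alpha$, the tree $T_{\alpha'}$ is a $G_{\alpha'}$-subtree of $T_\alpha$, and each of its vertices has the same stabiliser in $G_\alpha$ as in $G_{\alpha'}$.
\end{itemize}
Let $T_0$ be a single vertex. Its stabiliser $G_0\leq H$ is small.

Suppose that the trees have been constructed up to and including $T_\alpha$, with $\alpha<\lambda$. Then $G_\beta$ is tame for all $\beta\leq\alpha$, so Proposition~\ref{prop:step} gives a $\CO$-tree for $G_{\alpha+1}$ with tame vertex stabilisers and a vertex $v$ with stabiliser $G_\alpha$. Blow it up, using $T_\alpha$ at $v$ and a $\CO$-tree with small vertex stabilisers at a representative of each other orbit. By Lemma~\ref{lem:blow}, the result $T_{\alpha+1}$ has the required properties.

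For a non-zero limit ordinal $\beta$, put $T_\beta:=\bigcup_{\alpha<\beta}T_\alpha$. This is a tree on which $G_\beta=\bigcup_{\alpha<\beta}G_\alpha$ acts without inversions. By ($\dagger$), a vertex of $T_\alpha$ has the same stabiliser in $G_\beta$ as in $G_\alpha$, and then the same is true of an edge. So $T_\beta$ has the required properties.

Thus $T_\lambda$ is a $\CO$-tree for $G$ with small vertex stabilisers. By ($\dagger$), the vertex of $T_0$ has stabiliser $\ker d$.
\end{proof}

\subsection{The characterisation}

\begin{thm}\label{thm:ring}
Suppose that $\dH^2(G,M)=0$ for every discrete $R[G]$-module $M$. Then $G$ has a proper $\CO$-tree.
\end{thm}

\begin{proof}
Choose a compact open subgroup $H$. The $G$-set $E:=G/H\times G/H$ is proper, and $\partial(x,y):=y-x$ defines a surjection $\partial\colon R[E]\to N_H^G$. Since $\dH^2(G,\ker\partial)=0$, the induced map
\[
\Ext^1(R,R[E])\longrightarrow\Ext^1(R,N_H^G)
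\]
is surjective. So the extension $0\to N_H^G\to R[G/H]\to R\to 0$ is the push-out along $\partial$ of an extension $0\to R[E]\to A\to R\to 0$ of discrete modules. The corresponding map $A\to R[G/H]$ extends $\partial$ and induces the identity on $R$. It is therefore surjective.

Choose $a\in A$ mapping to the coset $H$. Then $d(g):=ga-a$ is a derivation $G\to R[E]$ satisfying \eqref{eq:lift}. Its kernel is the stabiliser of $a$, which is open and hence of finite index in the compact group $H$. Theorem~\ref{thm:main} applies. An open subgroup with a finite orbit on $G/H$ is compact, so the tree it provides is proper.
\end{proof}

\begin{thm}\label{thm:iff}
Suppose that some compact open subgroup of $G$ has invertible order in $R$. Then $\ccd_R(G)\leq 1$ if, and only if, $G$ has a proper $\CO$-tree whose vertex stabilisers have invertible order in $R$.
\end{thm}

\begin{proof}
By \S\ref{ss:coh}, the chain complex of such a tree is a projective resolution of $R$ of length at most $1$.

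Conversely, let $\ccd_R(G)\leq 1$. By Theorem~\ref{thm:ring}, it suffices to show that every compact open subgroup $K$ has invertible order. Choose an open normal subgroup $U$ of $K$ of invertible order. Then $R[G/U]$ is projective and $\Ext^1(N_U^G,-)=\dH^2(G,-)=0$, so $N_U^G$ is projective. Thus both modules are direct summands of modules $R[E]$, where $E$ is proper with stabilisers of invertible order.

For such $E$, the $R[K/U]$-module $R[E]^U\simeq R[U\backslash E]$ is projective, because the stabiliser of the point $Ue$ has order $|K_e:K_e\cap U|$, a unit in $R$. Hence
\[
0\longrightarrow (N_U^G)^U\longrightarrow R[G/U]^U\longrightarrow R\longrightarrow 0
\]
is a projective resolution over the finite group $K/U$. If $C\leq K/U$ has prime order $p$, it follows that $R/pR\simeq H^2(C,R)=0$. So $|K:U|$ is a unit in $R$, and $K$ has invertible order.
\end{proof}

\begin{cor}\label{cor:rat}
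One has $\ccd_\Q(G)\leq 1$ if, and only if, $G$ has a proper $\CO$-tree. If $G$ is compactly generated, the tree can be chosen cocompact.
\end{cor}

\begin{proof}
The equivalence is Theorem~\ref{thm:iff} for $R=\Q$. Suppose that $G=\langle U,S\rangle$ with $U$ compact open and $S$ finite, and let $x$ be a vertex fixed by $U$. The union of $Gx$ and the $G$-translates of the geodesics $[x,sx]$, $s\in S$, is a cocompact $G$-invariant subtree.
\end{proof}

Together with \S\ref{ss:trees}, this proves Theorems~C and~E. Note that inversions in Theorem~C(ii) are removed by subdividing the edges.

\begin{rem}\label{rem:modp}
Over $R=\F_p$, the profinite groups $\Z_p$ and $\Z_p^2$ have cohomological dimension $1$ and $2$, respectively. The first shows that Theorem~\ref{thm:iff} fails without its hypothesis. The second shows that the converse of Theorem~\ref{thm:ring} fails for general $R$.
\end{rem}

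Allowing $H$ to be non-compact in Theorem~\ref{thm:main} gives a relative version. For its discrete counterpart we refer to \cite[Chapter~IV]{dd}.

\begin{thm}\label{thm:rel}
Let $R=\Q$ and let $H\leq G$ be open. The discrete module $N_H^G$ is projective if, and only if, $G$ has a $\CO$-tree $T$ with a vertex $v$ such that $G_v=H$ and all vertices outside $Gv$ have compact stabilisers.
\end{thm}

\begin{proof}
Suppose that $N_H^G$ is projective. Choose a surjection $\partial\colon\Q[E]\to N_H^G$ with $E$ proper, and a section $\sigma$ of it. The derivation $d(g):=\sigma(gH-H)$ has kernel $H$ and satisfies \eqref{eq:lift}. Theorem~\ref{thm:main} gives a $\CO$-tree and a vertex $v$ with $G_v=H$, such that every vertex stabiliser $G_w$ has a finite orbit on $Gv$. If $w\notin Gv$, an open subgroup of finite index in $G_w$ fixes two distinct vertices, hence an edge. So $G_w$ is compact.

Conversely, given $T$ and $v$, the kernel of the augmentation $\Q[\euV(T)]\to\Q$ is isomorphic to the projective module $\Q[\euE(T)]$. It maps onto the projective module $\Q[\euV(T)\setminus Gv]$ with kernel $N_H^G$, so $N_H^G$ is projective.
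\end{proof}

\section{Accessibility of $\CO$-bounded t.d.l.c.~groups}\label{s:acc}

\subsection{An inequality for splittings}
In this subsection $G$ is unimodular, with Haar measure $\mu$. For a $G$-finite proper $G$-set $\Omega$, put
\[
\vol(\Omega):=\sum_{\omega\in G\backslash\Omega}\frac{1}{\mu(G_\omega)}.
\]
By unimodularity, this does not depend on the orbit representatives. The next lemma is the monotonicity of von Neumann dimension, and we include a direct proof.

\begin{lem}\label{lem:dim}
Let $\Omega$ and $\Omega'$ be $G$-finite proper $G$-sets. If there is a homomorphism of $\R[G]$-modules $\Phi\colon\R[\Omega]\to\R[\Omega']$ whose image is dense in $\ell^2(\Omega')$, then $\vol(\Omega')\leq\vol(\Omega)$.
\end{lem}

\begin{proof}
By $G$-finiteness and Fact~\ref{fact:proper}(b), the matrix of $\Phi$ has bounded entries, and boundedly many non-zero entries in each row and column. So $\Phi$ extends to a bounded operator $\ell^2(\Omega)\to\ell^2(\Omega')$ with dense image. The partial isometry $u$ in its polar decomposition is $G$-equivariant, by uniqueness, and satisfies $uu^*=1$. Hence the $G$-invariant function $m(\omega,\omega'):=\langle u\omega,\omega'\rangle^2$ satisfies
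\[
\sum_{\omega}m(\omega,\omega')=\|u^*\omega'\|^2=1,\qquad
\sum_{\omega'}m(\omega,\omega')=\|u\omega\|^2\leq 1.
\]
Consider the sum of $m(\omega,\omega')/\mu(G_\omega\cap G_{\omega'})$ over representatives of the $G$-orbits on $\Omega\times\Omega'$. By unimodularity it is independent of the representatives. The $G_{\omega'}$-orbit of $\omega$ has $\mu(G_{\omega'})/\mu(G_\omega\cap G_{\omega'})$ elements, and symmetrically. Grouping the terms by the second and then by the first coordinate gives
\[
\sum_{\omega'\in G\backslash\Omega'}\frac{1}{\mu(G_{\omega'})}\sum_{\omega\in\Omega}m(\omega,\omega')
=\sum_{\omega\in G\backslash\Omega}\frac{1}{\mu(G_{\omega})}\sum_{\omega'\in\Omega'}m(\omega,\omega').
\]
The left side is $\vol(\Omega')$, and the right side is at most $\vol(\Omega)$.
\end{proof}

For a cocompact $\CO$-tree $T$, let $W(T)$ be the set of vertices with compact stabiliser, and put
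\[
b_G(T):=\vol(\euE(T))-\vol(W(T)).
\]

\begin{prop}\label{prop:bound}
Let $G=\langle U,S\rangle$ be unimodular, with $U$ a compact open subgroup and $S$ finite. Then every cocompact $\CO$-tree $T$ for $G$ satisfies
\[
b_G(T)\leq\sum_{s\in S}\frac{1}{\mu(U\cap sUs^{-1})}.
\]
\end{prop}

\begin{proof}
Orient the edges of $T$ in a $G$-invariant way, with origin and terminus maps $o$ and $t$. For vertices $x$ and $y$, let $z(x,y)\in\R[\euE(T)]$ be the $1$-chain of the geodesic from $x$ to $y$. Choose a vertex $x_0$ fixed by $U$. Put $W:=W(T)$ and $Y:=\bigsqcup_{s\in S}G/(U\cap sUs^{-1})$. Vertices in $W$ have finite degree, because $T$ is cocompact. So we may define $\Phi\colon\R[Y\sqcup W]\to\R[\euE(T)]$ by
\[
\Phi\big(g(U\cap sUs^{-1})\big):=z(gx_0,gsx_0),\qquad
\Phi(w):=\sum_{t(e)=w}e-\sum_{o(e)=w}e.
\]
By Lemma~\ref{lem:dim}, it suffices to show that the image of $\Phi$ is dense in $\ell^2(\euE(T))$.

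Let $f\in\ell^2(\euE(T))$ be orthogonal to the image, and put $\varphi(x):=\langle f,z(x_0,x)\rangle$ for $x\in\euV(T)$. Then $f(e)=\varphi(t(e))-\varphi(o(e))$ for every edge $e$. Orthogonality to $\Phi(Y)$ shows that $g\mapsto\varphi(gx_0)$ is invariant under right multiplication by $S$. It is also invariant under right multiplication by $U$, so $\varphi$ vanishes on $Gx_0$. Orthogonality to $\Phi(W)$ shows that, at each $w\in W$, the value $\varphi(w)$ is the mean of the values at the neighbours of $w$.

For a vertex $v$ and $g\in G$ we now have
\[
\varphi(gv)=\varphi(gv)-\varphi(gx_0)=\langle f,g\,z(x_0,v)\rangle .
\]
Since $f$ tends to $0$ at infinity, Fact~\ref{fact:proper}(a) shows that $\{g\mid |\varphi(gv)|>\varepsilon\}$ is relatively compact for every $\varepsilon>0$. This set is a union of cosets of $G_v$. It is therefore empty if $v\notin W$, and a finite union of cosets if $v\in W$. As $T$ is cocompact, we conclude that $\varphi$ vanishes outside $W$ and that $\{x\mid |\varphi(x)|>\varepsilon\}$ is finite for every $\varepsilon>0$.

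Suppose that $\varphi\neq 0$. After a change of sign, $\varphi$ attains a positive maximum. The vertices where it is attained lie in $W$, so by the mean value property it is attained at all their neighbours too. Thus $\varphi$ is constant, contradicting $\varphi(x_0)=0$. Hence $\varphi=0$ and $f=0$.
\end{proof}

\subsection{Linnell's theorem for t.d.l.c.~groups}
A compactly generated t.d.l.c.~group is \emph{accessible} if it has a cocompact $\CO$-tree whose vertex stabilisers have at most one end (cf.~\cite{km,cmw}). We use H.~Abels' splitting theorem in the following form.

\begin{fact}[{\cite{abels}, \cite[Theorem~A$^*$ and Proposition~4.1]{cast}}]\label{fact:abels}
A compactly generated t.d.l.c.~group with more than one end is an HNN-extension $A\ast_C$, or an amalgam $A\ast_C B$ with $A\neq C\neq B$. Here $C$ is compact and open, and the vertex groups are compactly generated and open.
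\end{fact}

\begin{thm}\label{thm:acc}
Let $G$ be a compactly generated $\CO$-bounded t.d.l.c.~group. Then $G$ is accessible.
\end{thm}

\begin{proof}
Let $\mu$ be a left Haar measure, and let $c$ bound $\mu(U)$ for all compact open subgroups $U$. For such a $U$ and $g\in G$, the numbers $\mu(g^nUg^{-n})$, $n\in\Z$, form a bounded geometric progression. So they are all equal, and $G$ is unimodular. We equip open subgroups with the restriction of $\mu$.

Let $K$ be an inaccessible compactly generated open subgroup of $G$. Then $K$ has more than one end, and in particular it is non-compact. Let $\Sigma_K$ be the Bass--Serre tree of a splitting of $K$ as in Fact~\ref{fact:abels}. If all vertex groups were accessible, blowing up would show that $K$ is accessible. So one of them, say $A$, is inaccessible and hence non-compact. If the splitting is an amalgam with $B$ compact, then $\mu(B)\geq 2\mu(C)$ and $b_K(\Sigma_K)=\mu(C)^{-1}-\mu(B)^{-1}$. In all other cases $b_K(\Sigma_K)=\mu(C)^{-1}$. Therefore
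\begin{equation}\label{eq:gain}
b_K(\Sigma_K)\geq\frac{1}{2\mu(C)}\geq\frac{1}{2c}.
\end{equation}

Suppose that $G$ is inaccessible, and let $T_0$ be a single vertex. Assume inductively that $T_i$ is a cocompact $\CO$-tree for $G$ with a vertex $v$ whose stabiliser $K$ is compactly generated and inaccessible. Let $T_{i+1}$ be obtained by blowing up, with $\Sigma_K$ at $v$ and a single vertex at the other orbits. Then $T_{i+1}$ is cocompact and again has a compactly generated inaccessible vertex stabiliser. Since $v\notin W(T_i)$, Lemma~\ref{lem:blow} and \eqref{eq:gain} give
\[
b_G(T_{i+1})=b_G(T_i)+b_K(\Sigma_K)\geq b_G(T_i)+\frac{1}{2c}.
\]
So the sequence $b_G(T_i)$ is unbounded, which contradicts Proposition~\ref{prop:bound}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abels} H.~Abels, \emph{Specker-Kompaktifizierungen von lokal kompakten topologischen Gruppen}, Math. Z. \textbf{135} (1973/74), 325--361.

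\bibitem{blps} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999), 29--66.

\bibitem{cast} I.~Castellano, \emph{Rational discrete first degree cohomology for totally disconnected locally compact groups}, Math. Proc. Cambridge Philos. Soc. \textbf{168} (2020), 361--377.

\bibitem{cmw} I.~Castellano, B.~Marchionna and Th.~Weigel, \emph{Unimodular totally disconnected locally compact groups of rational discrete cohomological dimension one}, Math. Ann. \textbf{392} (2025), 933--964; arXiv:2201.10847.

\bibitem{cmn} I.~Castellano, N.~Mazza and B.~Nucinkis, \emph{On cohomological dimensions of totally disconnected locally compact groups}, arXiv:2601.12958.

\bibitem{cw} I.~Castellano and Th.~Weigel, \emph{Rational discrete cohomology for totally disconnected locally compact groups}, J. Algebra \textbf{453} (2016), 101--159.

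\bibitem{cohen} D.~E.~Cohen, \emph{Groups of cohomological dimension one}, Lecture Notes in Math. 245, Springer, 1972.

\bibitem{cor} Y.~Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, in: New directions in locally compact groups, London Math. Soc. Lecture Note Ser. 447, Cambridge Univ. Press, 2018; arXiv:1212.2229.

\bibitem{dicks} W.~Dicks, \emph{An improved proof of the Almost Stability Theorem}, arXiv:1811.00913.

\bibitem{dd} W.~Dicks and M.~J.~Dunwoody, \emph{Groups acting on graphs}, Cambridge Stud. Adv. Math. 17, Cambridge Univ. Press, 1989.

\bibitem{dun} M.~J.~Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979), 193--215.

\bibitem{ham} M.~Hamann, \emph{Accessibility in transitive graphs}, Combinatorica \textbf{38} (2018), 847--859; arXiv:1404.7677.

\bibitem{kap} I.~Kaplansky, \emph{Projective modules}, Ann. of Math. (2) \textbf{68} (1958), 372--377.

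\bibitem{km} B.~Kr\"on and R.~G.~M\"oller, \emph{Analogues of Cayley graphs for topological groups}, Math. Z. \textbf{258} (2008), 637--675.

\bibitem{lin} P.~A.~Linnell, \emph{On accessibility of groups}, J. Pure Appl. Algebra \textbf{30} (1983), 39--46.

\bibitem{serre} J-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{stall} J.~R.~Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. (2) \textbf{88} (1968), 312--334.

\bibitem{swan} R.~G.~Swan, \emph{Groups of cohomological dimension one}, J. Algebra \textbf{12} (1969), 585--610.

\bibitem{tw} C.~Thomassen and W.~Woess, \emph{Vertex-transitive graphs and accessibility}, J. Combin. Theory Ser. B \textbf{58} (1993), 248--268.

\end{thebibliography}

\end{document}
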